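\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\Y{\mathbb Y}
\def\T{\mathbb T}
\def\H{\mathcal H^{n-1}}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\cD{\mathcal D}
\def\a{\alpha}
\def\e{\varepsilon}
\def\s{\sigma}
\def\O{\Omega}
\def\bs{\setminus}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\begin{document}

\centerline{\Large\textbf{Plateau's laws imply local minimality and local uniqueness}}

\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\large\textbf{Abstract.}}

We prove the converse of Taylor's theorem: a surface in $\R^3$ that obeys Plateau's laws minimizes area near each of its points, tetrahedral points included. It is moreover the only minimizer there. Hence every 2-dimensional Almgren minimal set in $\R^3$ is locally unique at all its singular points.

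The result holds in every dimension for junctions modelled on simplex cones. It allows pressures and unequal surface tensions, and it comes with a quadratic lower bound for the excess area. The proof combines an approximate paired calibration with a weighted Poincar\'e inequality for partitions, and requires no regularity theory for the competitors.

\section{Introduction}

In Almgren's model \cite{Al76}, a soap film is a closed set whose area cannot be lowered by a Lipschitz deformation with small support. Taylor \cite{Ta} proved that such a film in $\R^3$ obeys Plateau's laws. It consists of minimal surfaces, which meet in threes at $120^\circ$ along curves, and these curves meet in fours at isolated points. Near each of its points the film is a $C^{1,\a}$ image of a plane, of the union $\Y$ of three half planes, or of the cone $\T$ over the edges of a regular tetrahedron.

This article answers two questions about that description. Is every surface that obeys Plateau's laws a soap film? Is a small piece of a soap film the only solution of its own Plateau problem?

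\subsection{The converse of Taylor's theorem}

Plateau's laws are first order conditions, so minimality does not follow from them formally. At a regular point it is classical, because a minimal graph is calibrated by its vertical translates. Along a triple curve it is a theorem of Lawlor and Morgan \cite{LM96}, valid in all dimensions and codimensions. The flat cone $\T$ is minimal by the paired calibration of \cite{LM94}. To our knowledge the remaining case, a tetrahedral point with curved faces, has been open.

We settle this case. Thus \emph{a reduced closed set in a domain of $\R^3$ is locally Almgren minimal if and only if it obeys Plateau's laws} (Theorem \ref{R3}). The sufficiency of the laws holds in $\R^n$ for every $n\ge3$, at every junction modelled on a regular simplex cone (Theorem \ref{local}). It also holds for bubble clusters, foams and immiscible fluids (Corollary \ref{fluids}).

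\subsection{Local uniqueness}

Solutions of Plateau's problem are not unique in general, but they are unique near regular points. Liang \cite[Section 1.2]{Li} asked whether the same is true near singular points. As a first step she proved that the plane, $\Y$ and $\T$ are unique, among limits of deformations and among topological competitors. More recently Caselli and Lihn \cite{CL} proved that these three cones are the only entire 2-dimensional minimal sets in $\R^3$, and that a minimal set close to $\T$ is a $C^{1,\a}$ image of it.

We answer Liang's question for all 2-dimensional minimal sets in $\R^3$: \emph{each of them is Almgren and topologically unique in all small balls centred at any of its points} (Theorem \ref{R3}). The underlying estimate is quantitative. In a ball of radius $r$, a competitor that reassigns a volume $v$ between the chambers has excess area at least $cv^2/r^{n+1}$ (Theorem \ref{main}).

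Two situations are outside the scope of the paper: curved junctions of codimension greater than one, and points whose tangent cone is not a simplex cone, such as Brakke's hypercube cone in $\R^4$ \cite{Br}.

\subsection{The method, and the plan of the paper}

A tetrahedral point presents three difficulties. The constant calibration of $\T$ saturates its constraints at every point of space, so it leaves no room for errors. The faces are only $C^{1,\a}$ at the vertex, and this is expected to be optimal \cite{CES}. Finally, a point has zero capacity in a surface, so the vertex can be moved at very small cost.

We therefore do not look for an exact calibration. We rotate the calibrating simplex from point to point so that its edges follow the normals of the faces. The resulting fields have an error in their divergence, which blows up at the vertex. The main new step is a weighted Poincar\'e inequality, valid for arbitrary partitions, which absorbs this error. To prove it we attach to each ordered pair of chambers one scalar height function on a fixed hyperplane. Its gradient is controlled by the tilt of the competitor, even across triple junctions, and a Hardy inequality applies to it.

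Paired calibrations are due to Lawlor and Morgan \cite{LM94} and Brakke \cite{Br}. Approximate calibrations made of rotated frames, and the associated relative energy, come from the work of Fischer, Hensel, Laux and Simon on planar networks \cite{FHLS1,FHLS2}, and from that of Hensel and Laux on double bubbles \cite{HL}. In those papers the junctions are smooth triple junctions. Another route to local minimality, due to White \cite{Wh} and to Morgan and Ros \cite{MR} for smooth surfaces, goes through the regularity of nearby minimizers. We do not use it.

Section 2 contains definitions and the regularity results that we need. In Section 3 we build the approximate calibration, and in Section 4 we prove the Poincar\'e inequality. The main theorems are stated and proved in Section 5.

\section{Definitions and preliminaries}

\subsection{Notation}

Throughout, $n\ge3$ and $0<\a<1$. We write $B(x,r)$ for an open ball in $\R^n$, $B_r=B(0,r)$, $|A|$ for Lebesgue measure and $\H$ for Hausdorff measure. A closed set is \emph{reduced} if it is the support of the restriction of $\H$ to it. The reduced boundary of a set $A$ of finite perimeter is $\partial^*A$. For such sets, and for $BV$ functions, we refer to \cite[Chapters 3 and 4]{AFP}.

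\subsection{Competitors and uniqueness}

Let $B$ be an open ball and let $E$ be closed in a neighbourhood of $\bar B$, with $\H(E\cap\bar B)<\infty$.

\begin{defn}
$1^\circ$ An \emph{Almgren competitor} for $E$ in $B$ is a set $f(E\cap B)$, where $f:B\to B$ is Lipschitz and is the identity outside a compact subset of $B$.

$2^\circ$ A \emph{topological competitor} for $E$ in $B$ is a relatively closed set $G\subset B$ with the following property. There is a compact convex set $Q\subset B$ such that $G\bs Q=(E\cap B)\bs Q$, and any two points of $B\bs(Q\cup E)$ that lie in different components of $B\bs E$ also lie in different components of $B\bs G$.

$3^\circ$ $E$ is \emph{Almgren} (resp.\ \emph{topologically}) \emph{minimal} in $B$ if $\H(G)\ge\H(E\cap B)$ for all competitors $G$ of the corresponding kind.
\end{defn}

In codimension one, $2^\circ$ is the notion of topological competitor of \cite{topo,Li}, whatever the nontrivial coefficient group. Every Almgren competitor is a topological competitor \cite[Proposition 3.7]{topo}.

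\begin{defn}
$1^\circ$ $E$ is \emph{topologically unique} in $B$ if it is topologically minimal there, and $E\cap B$ is the only reduced topological competitor of measure $\H(E\cap B)$.

$2^\circ$ Consider all Hausdorff limits $G$ of sets $G_j\cup(E\cap\partial B)$, where the $G_j$ are Almgren competitors. $E$ is \emph{Almgren unique} in $B$ if all these limits satisfy $\H(G)\ge\H(E\cap\bar B)$, and if equality for a reduced $G$ implies $G=E\cap\bar B$.
\end{defn}

These are the notions of \cite[Definition 3.1]{Li}, except that in $2^\circ$ we also allow limits that put mass on $\partial B$.

\subsection{Simplex cones and Plateau surfaces}

Fix $1\le k\le n$ and affinely independent points $z_0,\dots,z_k\in\R^n$. Put $z_{ij}=z_i-z_j$ and $\s_{ij}=|z_{ij}|$. The numbers $\s_{ij}$ are the surface tensions. For $i\in\{0,\dots,k\}$ and nonempty $I\subset\{0,\dots,k\}$, set
\[
C_i=\{x: z_i\cdot x>z_j\cdot x\text{ for all }j\ne i\},\qquad
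S_I=\bigcap_{i\in I}\bar C_i,\qquad S=\bigcup_{i<j}S_{ij}.
\]
Each $S_I$ is a convex polyhedral cone of dimension $n+1-|I|$. We call $S$ a \emph{simplex cone}, and a \emph{regular} one if all $\s_{ij}=1$. For $n=3$ and $k=1,2,3$, the regular simplex cones are the plane, $\Y$ and $\T$.

From now on $c$ and $C$ denote positive constants that depend only on $n$, $\a$ and the $z_i$. Hoffman's bound for systems of linear inequalities \cite{Ho} gives
\be\label{hoff}
\dist(x,S_I)\le C\sum_{i\in I}\dist(x,C_i).
\ee
We shall use the following consequence. If $x\in S_I\cap\bar B_r$ and $x'\in S_J\cap\bar B_r$, let $w$ be the point of $S_{I\cup J}$ nearest to $x$. Then
\be\label{mid}
w\in S_{I\cup J}\cap\bar B_r,\qquad |x-w|+|w-x'|\le C|x-x'|.
\ee

Suppose that a piece of $S$ is mapped onto a curved set by a map that is $C^1$ on each closed face. Write $E_I$ for the image of $S_I$, and $\nu_{ij}=-\nu_{ji}$ for the unit normal to $E_{ij}$ that corresponds to $z_{ij}/\s_{ij}$. It points into chamber $i$. Given constants $p_0,\dots,p_k$, the pressures, the equilibrium conditions are
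\begin{align}
\s_{ij}\dv_{E_{ij}}\nu_{ij}&=p_j-p_i &&\text{weakly in the interior of }E_{ij},\label{P1}\\
\s_{ij}\nu_{ij}+\s_{jl}\nu_{jl}+\s_{li}\nu_{li}&=0&&\text{on }E_{ijl}.\label{P2}
\end{align}

\begin{defn}\label{plateau}
A closed set $E$ has an \emph{equilibrium junction} at $x\in E$ if there are a simplex cone $S$, an exponent $\a$, and a homeomorphism $\phi$ from a neighbourhood of $0$ in $S$ onto a neighbourhood of $x$ in $E$, such that $\phi$ is $C^{1,\a}$ on each closed face, $\phi(y)=x+y+o(|y|)$, and \eqref{P1}, \eqref{P2} hold for some pressures.

A relatively closed subset $E$ of an open set $U\subset\R^n$ is a \emph{Plateau surface} if at each of its points it has an equilibrium junction with $S$ regular and all $p_i=0$.
\end{defn}

So the faces of a Plateau surface are minimal and meet at $120^\circ$. For $n=3$ these are exactly Plateau's laws. We shall work with a normalized form of the definition.

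\begin{defn}
An \emph{$\e$-junction} consists of numbers $p_i$ with $|p_i|\le\e$ and a map $\Phi:\R^n\to\R^n$ such that:

$1^\circ$ $\Phi(0)=0$, and $\Phi-\mathrm{id}$ is $\e$-Lipschitz;

$2^\circ$ $\Phi$ is $C^{1,\a}$ on each $S_{ij}\cap\bar B_4$, and the $\a$-H\"older seminorm of its differential there is at most $\e$;

$3^\circ$ the sets $E_I=\Phi(S_I)$ satisfy \eqref{P1} and \eqref{P2} in $B_3$.

We write $E=\Phi(S)$, and we call the sets $\O_i=\Phi(C_i)$ the \emph{chambers}.
\end{defn}

We always take $\e$ small. Then $\Phi$ is a bi-Lipschitz homeomorphism, and \eqref{hoff} holds with $E_I$ and $\O_i$ in place of $S_I$ and $C_i$.

\begin{lem}\label{rescale}
If $E$ has an equilibrium junction at $x$ and $\e>0$, then for all small $r$ the set $r^{-1}(E-x)$ coincides in $B_3$ with an $\e$-junction, whose pressures are $rp_i$.
\end{lem}

\begin{proof}
Let $\psi(y)=r^{-1}(\phi(ry)-x)-y$ on $S\cap\bar B_4$. On each face, the differential of $\psi$ is $O(r^\a)$ in $C^\a$ norm. By \eqref{mid}, $\psi$ has Lipschitz constant $O(r^\a)$. Extend it to $\R^n$ by Kirszbraun's theorem and put $\Phi=\mathrm{id}+\psi$.
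\end{proof}

\subsection{Regularity results}

\begin{thm}[Taylor \cite{Ta}; see also {\cite[Theorem 1.15]{Da}}]\label{taylor}
Let $E$ be a reduced 2-dimensional Almgren minimal set in an open subset of $\R^3$, and let $x\in E$. Near $x$, $E$ is the image of a plane, a $\Y$ or a $\T$ under a $C^{1,\a}$ diffeomorphism that maps $0$ to $x$ and whose differential at $0$ is the identity.
\end{thm}

The first variation gives \eqref{P1} and \eqref{P2}, so such a set is a Plateau surface. The next lemma is the quantitative form of the smoothness of triple junctions, proved by Kinderlehrer, Nirenberg and Spruck \cite{KNS}. We recall why it holds, using a variant of their hodograph transformation.

\begin{lem}\label{schauder}
Consider the flat junction defined by three of the $z_i$. Suppose that three hypersurfaces with a common boundary are, in $B_1$, graphs over the hyperplanes of its faces, and that their boundary is a graph over its spine, all with $C^{1,\a}$ norm at most $\delta$. Suppose that they satisfy \eqref{P1} and \eqref{P2} with $|p_i-p_j|\le\delta$. If $\delta$ is small, then in $B_{1/2}$ these graphs have $C^3$ norm at most $C\delta$. The same holds for a single face without boundary.
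\end{lem}

\begin{proof}
For a single face this is the interior Schauder estimate. For three faces $f=1,2,3$, let $\s_f$, $n_f$, $\tau_f$ be the tensions, unit normals and inner conormals of the flat junction, oriented so that $\sum\s_fn_f=\sum\s_f\tau_f=0$. Let $y$ be the variable along the spine. Let $g_f(t,y)$ be the graph functions, extended across the boundary with $C^{1,\a}$ norm at most $C\delta$. Choose linear forms $\mu_f$ on $\R^3$ such that $\gamma\cdot\tau_f=\mu_f(\gamma\cdot n_1,\gamma\cdot n_2,\gamma\cdot n_3)$ for all $\gamma$ orthogonal to the spine.

By the contraction principle, the system $u_f=g_f(s+\mu_f(u),y)$ has a unique small solution $u(s,y)\in\R^3$, and $\|u\|_{C^{1,\a}}\le C\delta$. If $y+\gamma(y)$ is on the common boundary, uniqueness gives $u_f(0,y)=\gamma(y)\cdot n_f$. Hence the faces are parametrized by
\[
(s,y)\mapsto y+(s+\mu_f(u))\tau_f+u_fn_f,\qquad s\ge0,
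\]
and $\sum\s_fu_f=0$ on $\{s=0\}$. Any variation of $u$ that respects this constraint keeps the three boundaries together.

The weighted area has a smooth density, equal to
\[
\sum_f\s_f\big(1+\partial_s\mu_f(u)+\tfrac12|\nabla u_f|^2\big)+O(|\nabla u|^3).
\]
The linear term has zero variation, since $\sum\s_f\tau_f=0$. So $u$ solves the Euler--Lagrange system of a Lagrangian that is uniformly convex for small gradients. The right-hand side is a smooth function of $\nabla u$ times the pressure differences. One component of $u$ satisfies a Dirichlet condition, and the other two satisfy the natural boundary conditions. Difference quotients and Schauder estimates for such systems \cite{ADN} give $\|u\|_{C^3}\le C\delta$ on a smaller half ball.
\end{proof}

\section{An approximate paired calibration}

In this section and the next we fix an $\e$-junction. Let $\Lambda$ be a nonempty finite union of linear subspaces of dimension $n-3$ that contains every $S_I$ with $|I|\ge4$. It is ch'osen in terms of the $z_i$ alone, and for $n=3$ it is $\{0\}$. Set
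\[
\Sigma=\Phi(\Lambda),\qquad \rho=\dist(\cdot,\Sigma),\qquad d_i=\dist(\cdot,\O_i),\qquad b_i=\rho^{\a-2}\min(d_i,\rho).
\]
Note that $\H(\Sigma)=0$, that $\rho\le2$ on $B_2$, and that $\rho^{\a-1}$ is integrable on $B_2$.

We first construct a H\"older continuous field of rotations adapted to all the faces. Let $W=\Phi(\bar B_{5/2})$, so that $B_{9/4}\subset W\subset B_3$.

\begin{lem}\label{frame}
There is a map $R:W\to SO(n)$ such that $\|R-\mathrm{Id}\|_{C^\a}\le C\e$, and $Rz_{ij}=\s_{ij}\nu_{ij}$ on $E_{ij}\cap W$ for all $i\ne j$.
\end{lem}

\begin{proof}
Let $V_I$ be the span of the $z_{ij}$ with $i,j\in I$, and let $x\in E_I\cap W$. By \eqref{P2}, the rule $z_{ij}\mapsto\s_{ij}\nu_{ij}(x)$ defines a linear map on $V_I$. It preserves the lengths of all edges of the simplex $(z_i)_{i\in I}$, so it is an isometry. The Gram--Schmidt process extends it to a rotation $G_I(x)$ that depends smoothly on the normals. Thus $\|G_I-\mathrm{Id}\|_{C^\a(E_I\cap W)}\le C\e$. For $|I|=1$ we take $G_I=\mathrm{Id}$.

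We define $R$ on $E_I\cap W$ by downward induction on $|I|$, in such a way that $R=G_I$ on $V_I$. For the full index set take $R=G_I$. For a smaller $I$, the map $R$ is already defined on the strata $E_J\cap W$ with $J\supsetneq I$. There $G_I^{-1}R$ fixes $V_I$, so its logarithm lies in $\mathfrak{so}(V_I^\perp)$, and this logarithm has $C^\a$ norm at most $C\e$. Extend it, entry by entry, to a map $A:E_I\cap W\to\mathfrak{so}(V_I^\perp)$ with the same kind of bound, and put $R=G_Ie^A$.

Two strata $E_I$ and $E_J$ meet along $E_{I\cup J}$, so the definitions agree. By \eqref{mid}, the H\"older bounds on the individual strata give a H\"older bound on their union. This closes the induction.
\end{proof}

\begin{pro}\label{fields}
There are locally Lipschitz vector fields $\xi_0,\dots,\xi_k$ on $B_2\bs\Sigma$ such that, with $\xi_{ij}=\xi_i-\xi_j$,

$1^\circ$ $|\xi_i-z_i|\le C\e$ and $|\xi_{ij}|\le\s_{ij}$;

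$2^\circ$ $\xi_{ij}=\s_{ij}\nu_{ij}$ on $E_{ij}$;

$3^\circ$ $|\nabla\xi_i|\le C\e\rho^{\a-1}$;

$4^\circ$ $|\dv\xi_{im}+p_i-p_m|\le C\e\,b_i$ on $\O_m\cap B_1$, for $i\ne m$.
\end{pro}

\begin{proof}
\emph{Step 1: choice of balls.} Let $K$ be a large constant, and let $x\in B_2\bs\Sigma$. Put $I(t)=\{j:d_j(x)<t\rho(x)\}$. This set is nonempty and increases with $t$. By \eqref{hoff} and the definition of $\Sigma$, the set $I(1/K)$ has at most three elements. Hence there is $t\in\{K^{-2},K^{-3},K^{-4}\}$ with $I(t)=I(Kt)=:I$.

By \eqref{hoff} again, there is $x'\in E_I$ with $|x-x'|\le Ct\rho(x)$. Put $s=Kt\rho(x)/2$. Only the chambers with index in $I$ meet $B(x',s)$, and $\rho$ is comparable to $s$ in that ball. Given any small constant $\theta$, we can choose $K$ so large that
\be\label{balls}
B(x,K^{-4}\rho(x))\subset B(x',\theta s).
\ee

\emph{Step 2: local frames.} Rescale $B(x',s)$ to the unit ball and rotate it by $R(x')^{-1}$. Put $\delta=C\e s^\a$. In this ball $E$ is empty, or it is $\delta$-close in $C^{1,\a}$ to the flat face or flat triple junction defined by $I$. The rescaled pressure differences are at most $\delta$. By Lemma \ref{schauder}, $E$ is $C\delta$-close to the flat model in $C^3$ on $B_{1/2}$.

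We claim that there is a continuous map $A:B_\theta\to\mathfrak{so}(n)$, of class $C^2$ with norm at most $C\delta$ on the closure of each chamber, such that $e^Az_{ij}=\s_{ij}\nu_{ij}$ on each face.

If $|I|=1$, take $A=0$. If $|I|=2$, let $e^A$ be, on the face, the rotation that takes $z_{ij}$ to $\s_{ij}\nu_{ij}$ within the plane they span. Extend $A$ as a constant in the direction $z_{ij}$.

Now let $|I|=3$. On the junction, the construction of $G_I$ gives a rotation $e^{A_0}$ that matches all three normals, with $\|A_0\|_{C^2}\le C\delta$. Extend $A_0$ to each face with the same bound. On the face $E_{ij}$, let $e^{A_{ij}}$ be $e^{A_0}$ followed by the rotation that takes $e^{A_0}z_{ij}$ to $\s_{ij}\nu_{ij}$ within the plane they span. Then $A_{ij}=A_0$ on the junction.

The two faces $E_{ij}$ and $E_{il}$ that bound the chamber $\O_i$ are transversal. So there are $C^3$ coordinates $(a,a',y)$, with uniform bounds, in which $\O_i$ is the quadrant $\{a>0,\ a'>0\}$, $E_{ij}\subset\{a'=0\}$ and $E_{il}\subset\{a=0\}$. In this chamber set
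\[
A(a,a',y)=A_{ij}(a,0,y)+A_{il}(0,a',y)-A_0(0,0,y).
\]
This map equals $A_{ij}$ and $A_{il}$ on the two faces, which proves the claim for a small constant $\theta$.

Return to the original coordinates. By \eqref{balls}, we have continuous fields $\xi_i^x=R(x')e^Az_i$ on $B(x,K^{-4}\rho(x))$. They satisfy $|\xi^x_{ij}|=\s_{ij}$ everywhere and $\xi^x_{ij}=\s_{ij}\nu_{ij}$ on $E_{ij}$. On each closed chamber, by Lemma \ref{frame} and the bound on $A$,
\be\label{loc}
|\xi^x_i-Rz_i|+\rho|\nabla\xi^x_i|+\rho^2|\nabla^2\xi^x_i|\le C\e\rho^\a.
\ee

\emph{Step 3: gluing.} Take a smooth Whitney partition of unity $(\chi_x)$ on $B_2\bs\Sigma$, subordinate to a family of these balls with bounded overlap, such that $\rho|\nabla\chi_x|+\rho^2|\nabla^2\chi_x|\le C$. Put $\xi_i=\sum\chi_x\xi_i^x$. Properties $1^\circ$ and $2^\circ$ are preserved by convex combinations. By \eqref{loc}, two local fields differ by at most $C\e\rho^\a$ where both are defined. Since $\sum\chi_x=1$, we get $3^\circ$, and also
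\be\label{second}
|\nabla^2\xi_i|\le C\e\rho^{\a-2}\quad\text{on each closed chamber, off }\Sigma.
\ee

\emph{Step 4: the divergence.} Let $g=\dv\xi_{im}+p_i-p_m$, computed in the chamber $\O_m$ and extended to $\bar\O_m\bs\Sigma$ by continuity. We show that $g=0$ on $E_{im}$.

Each $\xi^x_{im}$ has constant length and is normal to $E_{im}$. Therefore its one-sided normal derivative there is tangent to $E_{im}$, and its full divergence equals its tangential divergence. By \eqref{P1} this is $p_m-p_i$. The remaining term $\sum\nabla\chi_x\cdot\xi^x_{im}$ vanishes on $E_{im}$, because all the $\xi^x_{im}$ agree there. So $g=0$ on $E_{im}$.

Let $w\in\O_m\cap B_1$. If $d_i(w)\ge c\rho(w)$, then $4^\circ$ at $w$ follows from $3^\circ$ and $|p_i-p_m|\le2\e$. Otherwise, by \eqref{hoff} and the convexity of $C_m$, there is a path in $\bar\O_m$ from $w$ to $E_{im}$ of length at most $Cd_i(w)\le\rho(w)/2$. Integrating \eqref{second} along it gives $|g(w)|\le C\e\rho(w)^{\a-2}d_i(w)$.
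\end{proof}

We now compare $E$ with other partitions.

\begin{defn}
An \emph{admissible partition} is a partition $F=(F_0,\dots,F_k)$ of $B_2$ into sets of finite perimeter such that $F_i$ coincides with $\O_i$ in $B_2\bs\bar B_1$, up to null sets. Put $F_{ij}=\partial^*F_i\cap\partial^*F_j\cap B_2$, and let $n_{ij}$ be the unit normal to $F_{ij}$ that points into $F_i$. The \emph{energy}, \emph{tilt} and \emph{displacement} of $F$ are
\begin{gather*}
\cP(F)=\sum_{i<j}\s_{ij}\H(F_{ij})-\sum_ip_i|F_i|,\\
\cT(F)=\sum_{i<j}\int_{F_{ij}}(\s_{ij}-\xi_{ij}\cdot n_{ij})\,d\H,\qquad
\cD(F)=\sum_i\int_{F_i}b_i\,dx.
\end{gather*}
We write $\O$ for the admissible partition $(\O_i\cap B_2)_i$.
\end{defn}

Since $b_i\le\rho^{\a-1}$, the displacement is finite. Since $b_i=0$ on $\O_i$, only points whose label has changed contribute to it. The bound $|\xi_{ij}|\le\s_{ij}$ gives
\be\label{tilt}
\sum_{i<j}\int_{F_{ij}}\tau^2\,d\H\le C\cT(F),\qquad\text{where }\tau=|n_{ij}-\xi_{ij}/\s_{ij}|\text{ on }F_{ij}.
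\ee

Put $\Xi_F=\sum_i1_{F_i}\xi_i$. The $\xi_i$ are bounded and locally Lipschitz off $\Sigma$, their gradients are integrable, and $\Sigma$ has codimension three. Cutting off near $\Sigma$, we see that $\Xi_F\in BV(B_2)$ and that
\be\label{product}
D\Xi_F=\sum_i1_{F_i}\nabla\xi_i\,dx+\sum_{i<j}\xi_{ij}\otimes n_{ij}\,\H\llcorner F_{ij}.
\ee

\begin{pro}\label{identity}
Every admissible partition satisfies $\cP(F)-\cP(\O)\ge\cT(F)-C\e\cD(F)$.
\end{pro}

\begin{proof}
The field $\Xi_F-\Xi_\O$ has compact support in $B_2$, so its divergence has total mass zero. By \eqref{product} and Proposition \ref{fields} $2^\circ$, this means that
\[
\sum_{i<j}\int_{F_{ij}}\xi_{ij}\cdot n_{ij}\,d\H-\sum_{i<j}\s_{ij}\H(E_{ij}\cap B_2)+\sum_{i\ne m}\int_{F_i\cap\O_m}\dv\xi_{im}\,dx=0.
\]
Therefore
\[
\cP(F)-\cP(\O)=\cT(F)-\sum_{i\ne m}\int_{F_i\cap\O_m}(\dv\xi_{im}+p_i-p_m)\,dx,
\]
and we conclude with Proposition \ref{fields} $4^\circ$.
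\end{proof}

\section{A weighted Poincar\'e inequality for partitions}

We begin with a Hardy inequality whose gradient term is partly quadratic and partly linear. The linear part will account for the places where a competitor is far from calibrated.

\begin{lem}\label{hardy}
Let $Z\subset\R^{n-1}$ contain the origin and be the graph of a $1$-Lipschitz map over a linear subspace of dimension $n-3$. Put $r=\dist(\cdot,Z)$. Let $h\in BV(\R^{n-1})$ vanish outside the closed unit ball, and suppose that $|Dh|\le G\,dy+\mu$, where $0\le G\in L^2$ and $\mu$ is a finite positive measure. Then
\[
\int r^{\a-2}\min(h^2,r|h|)\,dy\le C\int G^2dy+C\mu(\R^{n-1}).
\]
\end{lem}

\begin{proof}
By mollification and Fatou's lemma, we may assume that $h$ is Lipschitz and supported in the ball of radius $2$, and that $\mu=m\,dy$. After a bi-Lipschitz shear, we may assume that $y=(w,y')\in\R^2\times\R^{n-3}$ and $r=|w|$.

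Let $\varphi(s)=\sqrt{1+s^2}-1$. Then
\[
\tfrac13\min(s^2,|s|)\le\varphi\le|s|,\qquad s\varphi'\le2\varphi,\qquad \varphi'^2\le\min(1,2\varphi).
\]
With $s=h/r$, the field $V=r^\a\varphi(s)\,(w,0)$ is in $W^{1,1}$ and has compact support. Its divergence is
\[
\dv V=r^\a\big((2+\a)\varphi-s\varphi'\big)+r^{\a-1}\varphi'\,w\cdot\nabla_wh\ \ge\ \a r^\a\varphi-r^\a|\varphi'|(G+m).
\]
We integrate this, using $|\varphi'|G\le\frac\a2\varphi+G^2/\a$ and $|\varphi'|m\le m$. Since $r$ is bounded on the support of $h$, we obtain $\int r^\a\varphi\le C\int G^2+C\int m$.
\end{proof}

\begin{pro}\label{poincare}
If $\e$ is small enough, every admissible partition satisfies $\cD(F)\le C\cT(F)$.
\end{pro}

\begin{proof}
Write $\cD=\cD(F)$ and $\cT=\cT(F)$. Fix $i\ne m$. We shall prove that
\be\label{goal}
\int_{F_i\cap\O_m}b_i\,dx\le C\cT+C\e^2\cD.
\ee
As $\cD$ is finite, the proposition follows by summing over all pairs and absorbing the last term.

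\emph{Step 1: a direction for slicing.} The $z_j$ are affinely independent. So there is a unit vector $e\notin\Lambda$ such that the numbers $z_j\cdot e$ are distinct, $z_i\cdot e$ is the largest and $z_m\cdot e$ is the smallest. We fix such an $e$ in terms of the $z_j$ alone, and we order the labels $j$ by the value of $z_j\cdot e$. For small $\e$, Proposition \ref{fields} $1^\circ$ gives
\be\label{order}
(\xi_j-\xi_l)\cdot e\ge c\quad\text{whenever }j\text{ is higher than }l.
\ee
Let $\pi$ be the orthogonal projection onto $e^\perp$. For $y\in e^\perp$, let $\ell_y$ be the part of the line $\{y+te\}$ that lies in $B_2$, oriented by $e$.

Put $L_j(x)=z_j\cdot\Phi^{-1}(x)$, so that $\O_j=\{L_j>L_l\text{ for all }l\ne j\}$. The map $\Phi^{-1}-\mathrm{id}$ is $2\e$-Lipschitz. Hence, if $j$ is higher than $l$, the function $L_j-L_l$ increases along each line $y+te$ with slope at least $c$. In particular the label of $\O$ is nondecreasing along these lines. Let $t_{jl}(y)$ be the zero of $L_j-L_l$ on the line. On $\O_l$ we have $0<L_l-L_j\le Cd_j$, and so
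\be\label{trans}
d_j(y+te)\ge c\,|t-t_{jl}(y)|\qquad\text{if }y+te\in\O_l,\ j\ne l.
\ee

For each subspace $\Lambda'$ of $\Lambda$, take a linear form $\lambda$ that vanishes on $\Lambda'$ with $\lambda(e)=1$. The Lipschitz function $\lambda\circ\Phi^{-1}$ vanishes on $\Phi(\Lambda')$ and increases along the lines with slope at least $1/2$. So $\dist(y+te,\Phi(\Lambda'))\ge c|t-t'|$ for some $t'=t'(y)$. Because $\a>0$, it follows that
\be\label{line}
\int_{\ell_y}\rho^{\a-1}\,dt\le C\qquad\text{for all }y.
\ee
Also, $\pi(\Phi(\Lambda'))$ is a $C\e$-Lipschitz graph over $\pi(\Lambda')$. So $\pi(\Sigma)$ is a finite union of sets $Z$ as in Lemma \ref{hardy}.

\emph{Step 2: good and bad lines.} Let $\kappa=\min_{j\ne l}|z_{jl}\cdot e|/\s_{jl}$. Call a point of $F_{jl}$ \emph{good} if $|n_{jl}-z_{jl}/\s_{jl}|\le\kappa/2$, and \emph{bad} otherwise. At bad points $\tau\ge\kappa/4$ when $\e$ is small. So by \eqref{tilt} the set of bad points has measure at most $C\cT$.

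For almost every $y$, the label of $F$ is a step function on $\ell_y$. It jumps exactly at the points where $\ell_y$ meets the interfaces, in the direction prescribed by the sign of $n_{jl}\cdot e$ \cite[Section 3.11]{AFP}. At a good point we have $|n_{jl}\cdot e|\ge\kappa/2$, and the label jumps upward. Let $N_g(y)$ and $N_b(y)$ be the numbers of good and bad points on $\ell_y$. At most $k$ upward jumps can occur in a row, so $N_g\le k(1+N_b)$.

Let $Y=\{y:N_b(y)\ge1\}$. By the area formula, $\int N_b\,dy\le C\cT$. The good points over $Y$ have measure at most $\frac2\kappa\int_YN_g\,dy\le C\int N_b\,dy$. Thus, if $M$ is the set of interface points that are bad or lie over $Y$,
\be\label{bad}
\H(Y)+\H(M)\le C\cT.
\ee
For almost every $y\notin Y$, the label of $F$ is nondecreasing along $\ell_y$ and has at most $k$ jumps.

\emph{Step 3: the height function.} Let $\Xi=\Xi_F-\Xi_\O$, and define
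\[
h(y)=\int_{\ell_y}\Xi\cdot e\,dt.
\]
This is a $BV$ function on $e^\perp$ that vanishes outside the closed unit ball. Since $\Xi$ has compact support, the push-forward by $\pi$ of any derivative of $\Xi$ in the direction $e$ is zero. So for $v\perp e$,
\[
\partial_vh=\pi_\#\big(\partial_v(\Xi\cdot e)-\partial_e(\Xi\cdot v)\big).
\]

We compute the right-hand side with \eqref{product}. The jump part is a component of $\xi_{jl}\wedge n_{jl}$. It vanishes on the interfaces of $\O$, by Proposition \ref{fields} $2^\circ$, and it is bounded by $C\tau$ on those of $F$. The absolutely continuous part vanishes outside $D=\bigcup_j(F_j\bs\O_j)$, and it is bounded by $C\e\rho^{\a-1}$ on $D$. Put
\[
J(y)=\int_{\ell_y}\rho^{\a-1}1_D\,dt,\qquad
G_0(y)=1_{y\notin Y}\sum_{\text{jump points }x\in\ell_y}\tau(x).
\]
By the area formula and the bound $|n_{jl}\cdot e|\ge\kappa/2$ at good points,
\be\label{Dh}
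|Dh|\le C(G_0+\e J)\,dy+C\,\pi_\#(\H\llcorner M).
\ee
The sum that defines $G_0$ has at most $k$ terms. So the Cauchy--Schwarz inequality, the area formula and \eqref{tilt} give
\be\label{G0}
\int G_0^2\,dy\le C\cT.
\ee

\emph{Step 4: the estimate for $J$.} Let $\beta(y)=\sum_j\int_{\ell_y}b_j1_{F_j}\,dt$, so that $\int\beta\,dy=\cD$. We claim that $J^2\le C\beta$.

Let $0<\lambda\le\frac12$, and consider the points of $\ell_y\cap F_j\cap\O_l$, where $j\ne l$. At those where $|t-t_{jl}|\ge\lambda\rho$, the bound \eqref{trans} gives $b_j\ge c\lambda\rho^{\a-1}$. They contribute at most $C\beta/\lambda$ to $J$. At the others, $\rho$ is within a factor $2$ of $\rho_0=\rho(y+t_{jl}e)$, because $\rho$ is $1$-Lipschitz, and $|t-t_{jl}|<2\lambda\rho_0$. They contribute at most $C\lambda\rho_0^\a\le C\lambda$. Hence
\[
J\le C(\beta/\lambda+\lambda).
\]
If $\beta\le\frac14$, the claim follows by optimizing in $\lambda$. If $\beta>\frac14$, it follows from \eqref{line}. Therefore
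\be\label{J}
\int J^2\,dy\le C\cD.
\ee

Let $r(y)=\dist(y,\pi(\Sigma))$. We apply Lemma \ref{hardy} to each piece of $\pi(\Sigma)$, and use \eqref{bad}, \eqref{Dh}, \eqref{G0} and \eqref{J}. This gives
\be\label{hbound}
\int r^{\a-2}\min(h^2,r|h|)\,dy\le C\cT+C\e^2\cD.
\ee

\emph{Step 5: the height controls the displacement.} Take $y\notin Y$, outside a null set, and suppose that $\ell_y$ meets $F_i\cap\O_m$ in a set of positive length. Let $x$ be a point of this set that is not a jump point.

Both labels are nondecreasing along $\ell_y$, with $i$ the highest and $m$ the lowest. So the label of $F$ is $i$ everywhere after $x$, and the label of $\O$ is $m$ everywhere before $x$. By \eqref{order}, it follows that $\Xi\cdot e\ge0$ along the whole of $\ell_y$, and that $\Xi\cdot e\ge c$ wherever the two labels differ.

The labels differ on $\ell_y\cap F_i\cap\O_m$, so this set has length at most $Ch(y)$. They also differ between $x$ and the point where the line enters $\O_i$. That point lies in $\bar B_1$, because $F$ and $\O$ agree outside $\bar B_1$. So $d_i(x)\le Ch(y)$.

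Finally $\rho\ge r(y)$ on $\ell_y$, and $\rho^{\a-2}\min(d,\rho)$ is decreasing in $\rho$ for fixed $d$. Thus
\[
\int_{\ell_y}b_i1_{F_i\cap\O_m}\,dt\le Ch\,r^{\a-2}\min(h,r)\qquad\text{for almost every }y\notin Y.
\]
For $y\in Y$ the same integral is at most $C$, by \eqref{line}. Integrating in $y$ and using \eqref{bad} and \eqref{hbound}, we obtain \eqref{goal}.
\end{proof}

\section{Minimality and uniqueness}

\subsection{Partitions}

\begin{thm}\label{main}
There are $\e_0>0$ and $c>0$, depending only on $n$, $\a$ and the $z_i$, such that for every $\e_0$-junction and every admissible partition $F$,
\[
\cP(F)-\cP(\O)\ge c\Big(\sum_i|F_i\bs\O_i|\Big)^2.
\]
In particular $\O$ is the only minimizer of $\cP$ among admissible partitions, up to null sets.
\end{thm}

\begin{proof}
By Propositions \ref{identity} and \ref{poincare}, if $\e_0$ is small then
\[
\cP(F)-\cP(\O)\ge\tfrac12\cT(F)\ge c\,\cD(F).
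\]
Let $D=\bigcup_i(F_i\bs\O_i)$, which lies in $\bar B_1$ up to a null set. On $\bar B_1$ we have $\rho\le1$ and $d_i\le1$, so $b_i\ge d_i$. Outside $\O_i$ we have $d_i\ge\dist(\cdot,E)$. The set $B_1\cap\{\dist(\cdot,E)<s\}$ has volume at most $Cs$. Therefore $\cD(F)\ge s(|D|-Cs)$ for every $s>0$, and the choice $s=|D|/(2C)$ finishes the proof.
\end{proof}

If the volumes of the chambers are fixed, the pressure terms cancel. Lemma \ref{rescale} then gives the following.

\begin{cor}\label{fluids}
Suppose that $E$ has an equilibrium junction at $x$, with arbitrary pressures and with tensions $\s_{ij}$ equal to the edge lengths of a nondegenerate simplex. For all small $r$, the chambers of $E$ in $B(x,2r)$ uniquely minimize $\sum_{i<j}\s_{ij}\H(F_{ij})$ among partitions that have the same volumes and agree with them outside $\bar B(x,r)$.
\end{cor}

With all $\s_{ij}=1$ this applies to bubble clusters and foams in equilibrium.

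\subsection{Plateau surfaces}

\begin{thm}\label{local}
Let $E$ be a Plateau surface in an open subset of $\R^n$, and let $x\in E$. There is $r_0>0$ such that, for every $r\le r_0$, the set $E$ is Almgren and topologically minimal in $B(x,r)$, and is Almgren and topologically unique there.
\end{thm}

\begin{proof}
By Lemma \ref{rescale}, we may assume that $E$ is an $\e_0$-junction with $\s_{ij}=1$ and $p_i=0$, and that the ball is $B_1$. Call a relatively closed set $G\subset B_2$ \emph{separating} if it coincides with $E$ in $B_2\bs\bar B_1$, and no component of $B_2\bs G$ meets two of the sets $\O_i\bs\bar B_1$. We claim that for every separating $G$,
\be\label{sep}
\H(G)\ge\H(E\cap B_2),
\ee
and that equality forces $E\cap B_2\subset G$ and $\H(G\bs E)=0$.

We may assume that $\H(G)<\infty$. Give each component of $B_2\bs G$ the label of the chamber that it meets outside $\bar B_1$, or the label $0$ if there is none. Let $F_i$ be the union of the components with label $i$. The boundary of $F_i$ in $B_2$ lies in $G$, so $F_i$ has finite perimeter \cite[Proposition 3.62]{AFP}. Thus $F$ is admissible, and its interfaces are essentially disjoint subsets of $G$. By Theorem \ref{main},
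\[
\H(G)\ge\cP(F)\ge\cP(\O)=\H(E\cap B_2).
\]
If equality holds, then $F=\O$ up to null sets. So $G$ contains almost all of $E\cap B_2$, and hence all of it, because $G$ is closed and $E$ is reduced. Equality of the measures then gives $\H(G\bs E)=0$. This proves the claim.

Let $G'$ be a topological competitor in $B_1$, with associated compact set $Q$, and let $G=G'\cup(E\cap B_2\bs B_1)$. We check that $G$ is separating. A path in $B_2\bs G$ with endpoints outside $\bar B_1$ splits into finitely many arcs with endpoints outside $Q$, each of which avoids $Q$ or lies in $B_1$. An arc that avoids $Q$ also avoids $E$, so it stays in one chamber. The endpoints of an arc in $B_1$ lie in the same component of $B_1\bs G'$, hence of $B_1\bs E$, so they too lie in one chamber. Thus $G$ is separating.

In particular, Almgren competitors give separating sets. So do their Hausdorff limits, since a compact path that avoids the limit also avoids the approximating sets from some index on. All the assertions now follow from \eqref{sep} and its case of equality.
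\end{proof}

\subsection{Soap films in $\R^3$}

\begin{thm}\label{R3}
Let $U\subset\R^3$ be open, and let $E\subset U$ be relatively closed and reduced. The following are equivalent.

$1^\circ$ Every point of $E$ is the centre of a ball in which $E$ is Almgren minimal.

$2^\circ$ $E$ obeys Plateau's laws, that is, $E$ is a Plateau surface.

$3^\circ$ For every $x\in E$ and all small $r$, the set $E$ is Almgren and topologically minimal in $B(x,r)$, and is Almgren and topologically unique there.
\end{thm}

\begin{proof}
That $1^\circ$ implies $2^\circ$ is Taylor's Theorem \ref{taylor}. That $2^\circ$ implies $3^\circ$ is Theorem \ref{local}. Clearly $3^\circ$ implies $1^\circ$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis and L. Nirenberg. Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II. \emph{Comm. Pure Appl. Math.}, 17:35--92, 1964.

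\bibitem{Al76} F. J. Almgren. Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints. \emph{Mem. Amer. Math. Soc.}, 4(165), 1976.

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.

\bibitem{Br} K. A. Brakke. Minimal cones on hypercubes. \emph{J. Geom. Anal.}, 1:329--338, 1991.

\bibitem{CL} M. Caselli and Z. Lihn. Tetrahedral points and classification of Almgren-minimizing sets in $\R^3$. arXiv:2610.24362, 2026.

\bibitem{CES} M. Colombo, N. Edelen and L. Spolaor. The singular set of minimal surfaces near polyhedral cones. \emph{J. Differential Geom.}, 120:411--503, 2022.

\bibitem{Da} G. David. $C^{1+\a}$-regularity for two-dimensional almost-minimal sets in $\R^n$. \emph{J. Geom. Anal.}, 20:837--954, 2010.

\bibitem{FHLS1} J. Fischer, S. Hensel, T. Laux and T. M. Simon. The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions. arXiv:2003.05478, 2020.

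\bibitem{FHLS2} J. Fischer, S. Hensel, T. Laux and T. M. Simon. Local minimizers of the interface length functional based on a concept of local paired calibrations. arXiv:2212.11840, 2022.

\bibitem{HL} S. Hensel and T. Laux. Weak-strong uniqueness for the mean curvature flow of double bubbles. \emph{Interfaces Free Bound.}, 25:37--107, 2023.

\bibitem{Ho} A. J. Hoffman. On approximate solutions of systems of linear inequalities. \emph{J. Res. Nat. Bur. Standards}, 49:263--265, 1952.

\bibitem{KNS} D. Kinderlehrer, L. Nirenberg and J. Spruck. Regularity in elliptic free boundary problems I. \emph{J. Analyse Math.}, 34:86--119, 1978.

\bibitem{LM94} G. Lawlor and F. Morgan. Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms. \emph{Pacific J. Math.}, 166:55--83, 1994.

\bibitem{LM96} G. Lawlor and F. Morgan. Curvy slicing proves that triple junctions locally minimize area. \emph{J. Differential Geom.}, 44:514--528, 1996.

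\bibitem{topo} X. Liang. Topological minimal sets and existence results. \emph{Calc. Var. Partial Differential Equations}, 47:523--546, 2013.

\bibitem{Li} X. Liang. Uniqueness of 2-dimensional minimal cones in $\R^3$. arXiv:1808.09695, 2018.

\bibitem{MR} F. Morgan and A. Ros. Stable constant-mean-curvature hypersurfaces are area minimizing in small $L^1$ neighborhoods. \emph{Interfaces Free Bound.}, 12:151--155, 2010.

\bibitem{Ta} J. E. Taylor. The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces. \emph{Ann. of Math.}, 103:489--539, 1976.

\bibitem{Wh} B. White. A strong minimax property of nondegenerate minimal submanifolds. \emph{J. Reine Angew. Math.}, 457:203--218, 1994.

\end{thebibliography}

\end{document}
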